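# Weak cosmic censorship for vacuum spacetimes with negative cosmological constant and toroidal symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 3+1 vacuum Einstein equations with negative cosmological constant, for $T^2$-symmetric data on the solid torus and a flat conformal boundary. We prove that conformal infinity is complete for every smooth initial data set. Weak cosmic censorship therefore holds in this class, which contains black holes, with no smallness or genericity assumption. If the total mass is negative, the solution is smooth for all time. This applies to symmetric perturbations of the AdS soliton.

## 1. Introduction

The purpose of this paper is to prove weak cosmic censorship for the equations
$$\mathrm{Ric}(g)=-3g \tag{1.1}$$
in 3+1 dimensions, for spacetimes with two commuting rotational symmetries and a regular axis. Both polarizations of the gravitational field are allowed. The data may be arbitrarily large and may contain trapped or anti-trapped surfaces. We begin with the static members of the class.

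### 1.1. Spacetimes with toroidal infinity

Let $G_0$ be a constant metric of determinant one on $T^2=(\mathbb R/2\pi\mathbb Z)^2$. The Kottler metrics
$$-(r^2-2M/r)\,d\tau^2+(r^2-2M/r)^{-1}dr^2+r^2G_0$$
solve (1.1) and have conformal boundary $(\mathbb R\times T^2,[-d\tau^2+G_0])$. They describe black holes if $M>0$ and naked singularities if $M<0$. The AdS soliton of Horowitz and Myers [20] has the same boundary and negative mass, but is smooth, with solid tori as slices. For its energy-minimizing property see [2, 4].

Numerical work of Craps, Lindgren and Taliotis [12] indicates that homogeneous excitations of the soliton either collapse or scatter indefinitely. A solution of negative mass cannot settle down to a Kottler black hole, which makes it a natural candidate for a naked singularity. For the related Eguchi–Hanson–AdS solitons, Dafermos and Holzegel conjectured that naked singularities do form, and Dold proved that horizons do not; see [14].

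### 1.2. The initial-boundary value problem

Let $\overline\Sigma=\overline{D^2}\times S^1$, with interior $\Sigma$. The group $T^2$ rotates the two factors, with generators $\partial_\varphi$ and $\partial_z$. The *axis* is the zero set of $\partial_\varphi$.

**Definition 1.1.** An *admissible data set* is a smooth $T^2$-invariant solution $(h,K)$ of the constraint equations for (1.1) on $\Sigma$ such that:

1. for a boundary defining function $s$, the metric $s^2h$, the tensor $sK$ and $s^{-1}$ times the Weyl tensor extend smoothly to $\overline\Sigma$;
2. the corner conditions hold to all orders for the boundary $(\mathbb R\times T^2,[-d\tau^2+G_0])$, which $\overline\Sigma$ meets orthogonally at $\tau=0$.

The corner conditions are identities between the jets of the data at $\partial\overline\Sigma$. They are necessary for a smooth conformal extension to exist.

**Theorem 1.2** (Friedrich [16], [17, Theorem 3.1]). *For admissible data there is a solution of (1.1) on some $(-t_0,t_0)\times\Sigma$ with a smooth conformal extension to $(-t_0,t_0)\times\overline\Sigma$ inducing the given initial and boundary data. It is unique up to diffeomorphism.*

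This leads to a maximal development, described in Section 2.1. Its conformal infinity is $\mathcal I=(\tau_-,\tau_+)\times T^2$. We call $\mathcal I$ *complete* if $\tau_\pm=\pm\infty$. The *total mass* $M$ is the constant value of the Hawking mass on $\mathcal I$.

**Remark 1.3.** Examples are easy to construct. Take $K=0$ and $h=ds^2+w^{4/3}G(s)$ with $\det G=1$. The constraints reduce to $w''=(\frac94-\frac3{16}|G'|^2)w$, with the norm of Section 2.2. Let the data agree with the soliton near $s=0$, and let $G=G_0$ for large $s$. If $w$ stays positive and is unbounded, the data are Kottler near infinity, hence admissible. Running $G$ quickly around a small loop lowers $w'$ by any desired amount. This gives admissible data with $w'<0$ somewhere, and such orbits are invisible from $\mathcal I$ by Lemma 2.3.

### 1.3. The weak cosmic censorship conjecture

Penrose's conjecture [22], in the formulation of [7], asks that infinity be complete. In our setting it reads as follows.

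**Conjecture 1.4.** *For generic admissible data, $\mathcal I$ is complete.*

Christodoulou [6] proved the analogous statement for the spherically symmetric Einstein-scalar field system, where genericity is necessary. For negative cosmological constant, Holzegel and Smulevici [18] and Dunn and Warnick [15] proved completeness for small symmetric perturbations of black holes. For cylindrical vacuum waves with zero cosmological constant, Berger, Chruściel and Moncrief [3] proved global regularity. There the area of the orbits solves a free wave equation and the gravitational waves decouple from it. This fails for (1.1).

The closest earlier result is due to Cicortas [10], for the circularly symmetric Einstein-scalar field system in 2+1 dimensions with negative cosmological constant. He establishes a mass gap for singularity formation and shows that generic $C^k$ data do not produce naked singularities. Cicortas and Rodnianski [11] construct locally naked singularities for that system.

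### 1.4. Completeness and global regularity for large data

Our main result proves Conjecture 1.4 with no exceptional set.

**Theorem 1.5** (Weak cosmic censorship). *The maximal development of every admissible data set has complete conformal infinity. Moreover, every orbit on the event horizon has area at most $4\pi^2(2M)^{2/3}$.*

**Theorem 1.6** (Global regularity for negative mass). *If $M<0$, the maximal development is a smooth spacetime $\mathbb R\times\Sigma$, with a smooth conformal extension to $\mathbb R\times\overline\Sigma$, and every point of it is visible from $\mathcal I$.*

To our knowledge, Theorem 1.5 is the first such result for the 3+1 vacuum equations in a class of large data with a regular axis in which black holes occur.

**Remark 1.7.** For $M\ge0$ we do not exclude a singular point of the axis on the boundary of the past of $\mathcal I$. We show that such a point is never seen in finite boundary time. The definition of naked singularity in [10] is by the Penrose diagram and, as pointed out there, includes some spacetimes with complete infinity. We make no claim about the genericity of such diagrams.

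The proof rests on a dichotomy for the sign of the Hawking mass $m$ on the past light cone of a point of the axis.

- If $m\geq0$ on the cone, light needs a boundary time of at least $c/r$ to travel from area radius $r$ to infinity. Since $r\to0$ at the vertex, $\mathcal I$ is complete.
- If $m<0$ somewhere on the cone, the cosmological term is subcritical near the vertex. The equations become a perturbation of the radial wave map equation from $\mathbb R^{2+1}$ to $\mathbb H^2$, and we show that the vertex is regular.

In the second case we prove non-concentration of energy and then regularity for small energy. This is the scheme of Christodoulou and Tahvildar-Zadeh [8] and Shatah and Tahvildar-Zadeh [23], carried over to self-gravitating wave maps by Andersson, Gudapati and Szeftel [1]. From these works we take the Gronwall argument near the cone in Lemma 6.4, and the idea of bounding only the derivative $\partial_v$ pointwise in Section 7. Their representation formulas are replaced here by a compactness argument.

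Section 2 sets up null coordinates and the mass. Section 3 contains lower bounds for the boundary time. Section 4 treats points away from the axis, including those at infinity. In Section 5 we state the regularity theorem for the axis and deduce Theorems 1.5 and 1.6 from it. Its proof occupies Sections 6–8.

## 2. Null coordinates

By time reversal it suffices to consider the future.

### 2.1. The maximal development

By uniqueness, the local solution inherits the $T^2$ action. The two twist scalars of an Einstein metric with this symmetry are constant, and they vanish on the axis. As in [9], the metric therefore has the form
$$g=-\Omega^2du\,dv+R\,G,\qquad G=e^P(dz+W\,d\varphi)^2+e^{-P}d\varphi^2, \tag{2.1}$$
with coefficients depending on $(u,v)$. We write
$$u=t-x,\quad v=t+x,\quad r=\sqrt R,\quad \rho=1/r,\quad X=Re^P=g(\partial_z,\partial_z).$$

We normalize $u,v$ so that the axis is $x=0$ and $\mathcal I$ is $x=1$. To do so, straighten the two boundaries locally and move the initial slice slightly near $\mathcal I$, so that it is a level set of the local time function. Extend the local coordinates $x$ along the slice and set $t=0$ there. Then $u,v$ are determined by reflection.

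Smoothness at the axis means that $\Omega$, $X$, $R/x$ and $W$ are smooth even functions of $x$, the first three positive, with
$$W=0,\qquad X\Omega^2=R_x^2\qquad\text{at }x=0. \tag{2.2}$$
Smoothness at infinity means that $\rho^2g$ is smooth and nondegenerate up to $x=1$, where $\rho$ vanishes to first order. On $\mathcal I$ we have $G=G_0$ and $d\tau=\rho\Omega\,dt$.

Let $\mathcal S=\{t\ge0,\ 0\le x\le1\}$. A *development* is a smooth solution on a relatively open past subset of $\mathcal S$ containing $\{t=0\}$. A *slice* is a smooth graph $t=\gamma(x)>0$ with $|\gamma'|<1$ and $\gamma$ constant near both ends. Every point of an open past set containing $\{t=0\}$ lies below a slice contained in that set. Applying local uniqueness along the slices $s\gamma$, $0<s\le1$, we see that two developments agree where both are defined. Their union is the maximal development $\mathcal Q$.

We use two continuation criteria.

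**(C1)** *If the region below a slice lies in $\mathcal Q$ and the solution extends smoothly to the slice, then the slice lies in $\mathcal Q$.* Indeed, the induced data are admissible by continuity, so Theorem 1.2 applies.

**(C2)** *Let $p$ be an interior point of $\mathcal S$ with $J^-(p)\setminus\{p\}\subset\mathcal Q$. If $\log r$, $\log\Omega$, $P$, $W$ are bounded in $C^1$ on $J^-(p)\setminus\{p\}$ near $p$, then $p\in\mathcal Q$.* This is the standard criterion for the characteristic problem for the semilinear 1+1 system below; compare [13, 21].

### 2.2. The Einstein equations

We regard $G$ as a map into $\mathbb H^2$, with metric $dP^2+e^{2P}dW^2$ and pull-back connection $D$. Equation (1.1) is equivalent to
$$\partial_u(\Omega^{-2}r_u)=-\tfrac14r\Omega^{-2}|G_u|^2,\qquad \partial_v(\Omega^{-2}r_v)=-\tfrac14r\Omega^{-2}|G_v|^2, \tag{2.3}$$
$$R_{uv}=-\tfrac32\Omega^2R, \tag{2.4}$$
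$$(\log\Omega^2)_{uv}=2r^{-2}r_ur_v-\tfrac12\langle G_u,G_v\rangle, \tag{2.5}$$
$$D_u(rG_v)=-r_vG_u,\qquad D_v(rG_u)=-r_uG_v. \tag{2.6}$$

### 2.3. The mass

Set
$$f=g(\nabla r,\nabla r)=-4\Omega^{-2}r_ur_v,\qquad m=\tfrac r2(r^2-f).$$
From (2.3) and (2.4),
$$m_u=-\tfrac12r^2\Omega^{-2}r_v|G_u|^2,\qquad m_v=-\tfrac12r^2\Omega^{-2}r_u|G_v|^2. \tag{2.7}$$

Near $\mathcal I$ we use
$$a=G_u/\rho_u,\qquad b=G_v/\rho_v,\qquad B=\rho^2f=1-2m\rho^3,\qquad \mu=\frac{\rho_{uv}}{\rho_u\rho_v}.$$
Equation (2.4) gives $\mu=-6m\rho^2/B$. Equations (2.6) and (2.7) become
$$\frac{D_va}{\rho_v}=\frac{a+b}\rho-\mu a,\qquad \frac{D_ub}{\rho_u}=\frac{a+b}\rho-\mu b, \tag{2.8}$$
$$\frac{m_u}{\rho_u}=-\frac{B|a|^2}{8\rho^2},\qquad \frac{m_v}{\rho_v}=-\frac{B|b|^2}{8\rho^2}. \tag{2.9}$$

**Lemma 2.1.** *Near each point of $\mathcal I$ we have $a,b=O(\rho^2)$. The mass is smooth up to $\mathcal I$ and equals a constant $M$ there.*

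*Proof.* On $\mathcal I$ we have $\rho_u=-\rho_v>0$, so $a$, $b$, $\mu$ and $B=-4\rho_u\rho_v/(\rho\Omega)^2$ are smooth. There, (2.8) gives $a+b=0$, while $G_t=0$ gives $a=b$. Hence $a=\rho a_1$ and $b=\rho b_1$. Now (2.8) gives $a_1=a_1+b_1=b_1$ on $\mathcal I$, so both vanish. By (2.9), $dm$ is smooth and vanishes on $\mathcal I$. ∎

**Definition 2.2.** Let $u_*\in(-1,\infty]$ be such that $\mathcal Q\cap\{x=1\}=\{x=1,\ u<u_*\}$. For $1\le v<u_*+2$, let $V(v)$ be the value of $\tau$ at the point where the ingoing ray $v$ leaves $\mathcal I$.

Thus $\{u<u_*\}\subset\mathcal Q$ is the causal past of $\mathcal I$, and $\tau_+=\sup V$. Since $B=1$ on $\mathcal I$, we have $V'=-2\rho_v$ there.

**Lemma 2.3.** *We have $r_v>0$ on $\{u<u_*\}$, and $r_u<0$ at all points of $\mathcal Q$ with $u\ge0$ or $v\ge1$.*

*Proof.* Near $\mathcal I$ we have $r_u<0<r_v$. By (2.3), $r_v>0$ along every outgoing ray reaching $\mathcal I$, and $r_u<0$ along every ingoing ray leaving $\mathcal I$. If $u\ge0$, the outgoing ray starts on the axis, where $R_u<0$, and $R_{uv}<0$ by (2.4). ∎

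Wherever $r_u<0<r_v$, equations (2.3) and (2.7) give
$$m_u\le0\le m_v,\qquad \kappa_u\le0,\qquad\text{where }\kappa=\frac{r_v}f=-\frac{\Omega^2}{4r_u}. \tag{2.10}$$
In particular $m\le M$ at points with $u<u_*$ and either $u\ge0$ or $v\ge1$.

## 3. Lower bounds for the boundary time

### 3.1. The time of flight

**Lemma 3.1.** *For $u<u_*$ and $v\ge1$ we have $\kappa(u,v)\le V'(v)/2$. Consequently*
$$V(u+2)-V(v)\ge2\int_{r(u,v)}^\infty\frac{dr}f,$$
*the integral being taken along the outgoing ray through $(u,v)$.*

*Proof.* On $\mathcal I$ we have $\kappa=-\rho_v/B=V'/2$. Use (2.10) and $\kappa\,dv=dr/f$. ∎

**Lemma 3.2.** *If $0<u_*<\infty$ and $\tau_+<\infty$, then $m(u,u_*)<0$ for some $u\in[0,u_*)$.*

*Proof.* Let $u_0=\max(0,u_*-1)$, and suppose that $m(u,u_*)\ge0$ for all $u\in[u_0,u_*)$. Then $f\le r^2$ on the outgoing ray from $(u,u_*)$. By (2.10) and Lemma 3.1,
$$\frac1{r(u,u_*)}\le\int_{u_*}^{u+2}\kappa(u,v)\,dv\le\int_{u_*}^{u_0+2}\kappa(u_0,v)\,dv+\frac{\tau_+-V(u_0+2)}2.$$
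The right side is finite and independent of $u$. But (2.4) gives
$$R(u,u_*)\le\int_u^{u_*}R_v(u_0,v)\,dv\to0\qquad\text{as }u\to u_*,$$
a contradiction. ∎

### 3.2. Reflections do not accumulate

The next proof contains a non-sharp version, on null cones, of the energy inequality in [2].

**Lemma 3.3.** *If $u_*=\infty$, then $\tau_+=\infty$.*

*Proof.* Parametrize an outgoing ray from the axis by $r$, and let a prime denote $d/dr$. By (2.7),
$$m'=\tfrac18r(r^3-2m)|G'|^2. \tag{3.1}$$
On the initial interval where $m<0$, this gives
$$(\log|m|)'\le-\tfrac14rP'^2\le P'+\tfrac1r.$$
So $-8m/(re^P)=-8mr/X$ is nonincreasing there. Since $-8mr=g(\nabla R,\nabla R)-4R^2$, its limit at the axis is $1$ by (2.2). Hence $-8m\le re^P$ on the whole ray.

Put $\nu=(M-m)/r^3$ and let $P_0$ be the value of $P$ on $\mathcal I$. For $r^3\ge4|M|$, (3.1) gives $\int_r^\infty s^4|G'|^2ds\le16(M-m)$. By Cauchy–Schwarz, $|P-P_0|\le3\sqrt\nu$. Therefore
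$$\nu\le\frac M{r^3}+\frac{e^{P_0+3\sqrt\nu}}{8r^2}.$$
Choose $r_0$ with $r_0^3\ge4|M|$ and $2r_0^2\ge e^{P_0+3}$. For $r\ge r_0$, the bound $\nu\le1$ implies $\nu\le\frac12$. Since $\nu\to0$ at infinity, $\nu\le\frac12$ for all $r\ge r_0$, and so $f\le3r^2$ there.

Lemma 3.1 now yields $V(u+2)-V(u)\ge2/(3r_0)$ for all $u\ge1$. As $r_0$ depends only on $M$ and $G_0$, the lemma follows. ∎

## 4. Extension away from the axis

When $u_*<\infty$, we write $\mathcal N=\mathcal S\cap\{u=u_*,\ x<1\}$. Its past endpoint lies on the initial slice if $u_*\le0$, and on the axis otherwise.

### 4.1. Interior points

**Proposition 4.1.** *If the past endpoint of $\mathcal N$ lies in $\mathcal Q$, then $\mathcal N\subset\mathcal Q$.*

*Proof.* Otherwise let $p=(u_*,v_2)$ be the first point of $\mathcal N$ outside $\mathcal Q$. Consider a small rectangle $[u_1,u_*]\times[v_1,v_2]$ with $p$ removed. It lies in $\mathcal Q$, and the solution is smooth on its two past sides.

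By Lemma 2.3 and (2.4), we have $0\le R_v\le C$ in the rectangle. So $R$ is bounded above and away from zero. Also
$$R_u(u,v_2)\le R_u(u,v)\le C,\qquad \int_{u_1}^uR_u(u',v_2)\,du'\ge-R(u_1,v_2).$$
Hence $\alpha(u)=\sup_v|R_u(u,v)|$ is integrable on $(u_1,u_*)$.

Let $\Theta(u)=\sup_v|G_v(u,v)|$. Integrating (2.6) gives
$$|G_u|\lesssim1+\alpha\Theta,\qquad \Theta(u)\lesssim1+\int_{u_1}^u\alpha\Theta\,du'.$$
By Gronwall's inequality $\Theta$ is bounded. The right side of (2.5) is then $O(1+\alpha)$, so $\log\Omega$ is bounded. Now (2.4) bounds $R_u$, and the bounds on $G_u$ and on the derivatives of $\log\Omega$ follow. By (C2), $p\in\mathcal Q$, a contradiction. ∎

### 4.2. Points at infinity

**Proposition 4.2.** *Let $q=(u_1,v_1)\in\mathcal Q$ satisfy $0<x<1$, $v_1\ge1$ and $r(q)^3>2M$. Then $u_1\le u_*$.*

*Proof.* Let $\Delta=\mathcal S\cap\{u\le u_1,\ v\ge v_1\}$. Its side $v=v_1$ is a compact subset of $\mathcal Q$. We bound all derivatives of $\rho^2g$ on $\mathcal Q\cap\Delta$. The estimates are made on the compact sets $J^-(q')\cap\Delta$, $q'\in\mathcal Q\cap\Delta$, with constants independent of $q'$.

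*Step 1: the mass.* We have $r_u<0$ by Lemma 2.3. If $r_v$ had a zero, take one with least $t$. In its past within $\Delta$ we have $r_v\ge0$. So $r\ge r(q)$ and $m\le M$ at that point, giving $f>0$, a contradiction. Hence $r_v>0$, and
$$r\ge r(q),\qquad m(q)\le m\le M,\qquad B\approx1.$$

*Step 2: ingoing coordinates.* We use $(V,\rho)$ as coordinates, as in [5], with a prime for $\partial_\rho$. Put $c=-\rho_v/(dV/dv)$. Then
$$\mathcal L:=\rho_v^{-1}\partial_v=\partial_\rho-c^{-1}\partial_V,\qquad c'=\mu c,\qquad c|_{\rho=0}=\tfrac12.$$
So $c\approx1$. Since $dV=-d\rho/c$ along outgoing rays, $V$ is bounded.

The orthonormal frame $(\partial_P,e^{-P}\partial_W)$ identifies tangent vectors of $\mathbb H^2$ with complex numbers. The connection is then given by $\Gamma(a,b)=i(\operatorname{Im}a)b$, and (2.8) reads
$$\mathcal La+\Gamma(b,a)=\frac{a+b}\rho-\mu a,\qquad \Big(\frac b\rho\Big)'+\Gamma\Big(a,\frac b\rho\Big)=\frac a{\rho^2}-\mu\frac b\rho. \tag{4.1}$$
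Terms of the form $\Gamma(b,\cdot)$ do not affect moduli.

By (2.9) and Step 1, $\int|b|^2\rho^{-2}d\rho\lesssim1$ along outgoing rays. The first equation in (4.1) says
$$(\mathcal L+\Gamma(b,\cdot)+\mu)(a/\rho)=b/\rho^2.$$
Integrating from $v=v_1$ and using Cauchy–Schwarz gives $|a|/\rho\lesssim\rho^{-1/2}$. In particular $a$ is bounded.

*Step 3: a regular transport equation.* Set $p=a'/\rho$, $w=a/\rho^2$ and $y=b/\rho^2$. These are smooth by Lemma 2.1. Differentiate the first equation in (4.1), using $[\partial_\rho,\mathcal L]=\mu(\partial_\rho-\mathcal L)$ and the second equation. The singular terms cancel, and we obtain
$$\mathcal Lp+\Gamma(b,p)=-2\mu p-(\rho\mu'-\mu+\rho\mu^2)w-\Gamma(a,y)-\Gamma(w+y,a)+\rho\,\Gamma(\Gamma(a,y),a). \tag{4.2}$$
By (2.9), $\mu'$ is a polynomial in $\rho,a,m,B^{-1}$. So the right side of (4.2) is real-linear in $(p,w,y)$, with coefficients polynomial in these bounded quantities.

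Let $N_k(V)$ be the $C^k$ norm of $p(V,\cdot)$. We have
$$w(\rho)=\int_0^1s\,p(s\rho)\,ds,\qquad y(\rho)=\int_0^1(b/\rho)'(s\rho)\,ds. \tag{4.3}$$
With (4.1), this gives $|w|+|y|\lesssim N_0$. Integrating (4.2) along outgoing rays gives $N_0(V)\lesssim1+\int^VN_0$. Thus $N_0$ is bounded.

Suppose that $N_{k-1}$ is bounded. The equations for $a'$, $m'$, $c'$ and $(b/\rho)'$ bound $a,m,c,b/\rho$ in $C^k$. Then (4.1) and (4.3) give $\|w\|_{C^k}+\|y\|_{C^k}\lesssim1+N_k$. Multiplying (4.2) by $c$ and differentiating $k$ times,
$$|(\partial_V-c\,\partial_\rho)\partial_\rho^kp|\lesssim1+N_k.$$
So $N_k$ is bounded, by Gronwall's inequality.

Equation (4.2) now bounds $\partial_V\partial_\rho^kp$ for all $k$. The equations in $\rho$ have initial values independent of $V$, so they bound the corresponding derivatives of the other unknowns. Iterating, all derivatives of $p,a,b,m,c$ and $G$ in $(V,\rho)$ are bounded.

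*Step 4: continuation.* The function $u$ solves $(\partial_V-c\partial_\rho)u=0$, with smooth data on $v=v_1$ satisfying $u'>0$. Hence all its derivatives are bounded and $u'\approx1$. Also $v=u(V,0)+2$ and $dv/dV=\frac12u'(V,0)$. Consequently $\rho$, $G$ and $(\rho\Omega)^2=-4\rho_u\rho_v/B$ have bounded derivatives of all orders in $(u,v)$, and $\rho_u$, $-\rho_v$, $\rho\Omega$ are bounded below.

The set $\mathcal U=\mathcal Q\cup\{u<u_1,\ v>v_1\}$ is an open past set. Let $\gamma$ be a slice in $\mathcal U$, and let $s_*$ be the supremum of those $s\le1$ for which the slice $s\gamma$ lies in $\mathcal Q$. By our bounds the solution extends smoothly to $s_*\gamma$. By (C1) this slice lies in $\mathcal Q$, and by openness $s_*=1$. Thus $\mathcal U=\mathcal Q$, which gives $u_*\ge u_1$. ∎

**Corollary 4.3.** *If $u_*<\infty$ and the past endpoint of $\mathcal N$ lies in $\mathcal Q$, then $r^3\le2M$ on $\mathcal N$ and $\tau_+=\infty$.*

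*Proof.* By Proposition 4.1, $\mathcal N\subset\mathcal Q$. Since $\mathcal Q$ is open, Proposition 4.2 gives $r^3\le2M$ on the part of $\mathcal N$ near $x=1$. As $r_v\ge0$, this holds on all of $\mathcal N$.

Fix a point $(u_*,v_0)\in\mathcal N$ off the axis with $v_0\ge1$. By (2.10), $m\ge m_0:=m(u_*,v_0)$ on $\{u<u_*,\ v\ge v_0\}$. Letting $u\to u_*$ in Lemma 3.1, we get
$$\tau_+-V(v)\ge2\int_{(2M)^{1/3}}^\infty\frac{dr}{r^2+2|m_0|/r}>0\qquad\text{for }v_0\le v<u_*+2.$$
Since $V(v)\to\tau_+$ as $v\to u_*+2$, this forces $\tau_+=\infty$. ∎

## 5. Completeness of conformal infinity

What remains is to understand the point $O=(u_*,u_*)$ of the axis.

**Theorem 5.1** (Negative mass implies regularity). *Suppose that $0<u_*<\infty$ and that $m(u,u_*)<0$ for some $u\in[0,u_*)$. Then $O\in\mathcal Q$.*

We first deduce the main results from it.

*Proof of Theorem 1.5.* Suppose that $\tau_+<\infty$. By Lemma 3.3, $u_*<\infty$. The past endpoint of $\mathcal N$ lies in $\mathcal Q$. This is clear if $u_*\le0$, and follows from Lemma 3.2 and Theorem 5.1 if $u_*>0$. Corollary 4.3 then gives $\tau_+=\infty$, a contradiction.

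The event horizon is $\mathcal N\cap\mathcal Q$. If it is nonempty, it contains the past endpoint of $\mathcal N$. The orbits have area $4\pi^2r^2$, so the area bound also follows from Corollary 4.3. ∎

*Proof of Theorem 1.6.* Suppose that $M<0$ and $u_*<\infty$. If $u_*>0$, then $m\le M<0$ on $\{0\le u<u_*\}$, so Theorem 5.1 applies. In either case the past endpoint of $\mathcal N$ lies in $\mathcal Q$. Corollary 4.3 gives $r^3\le2M<0$, which is absurd. Hence $u_*=\infty$ and $\mathcal Q=\mathcal S$. ∎

The remaining sections prove Theorem 5.1.

## 6. Non-concentration of energy

Translate $t$ so that $O=(0,0)$. For $0<\eta\le\ell$ put
$$\mathcal D(\ell,\eta)=\{-\ell\le u<0,\ u\le v\le\eta\}\subset\mathcal Q.$$
By hypothesis, continuity and (2.10), there are small $\ell_0,\eta_0$ and $m_0>0$ such that $m\le-m_0$ and $r_u<0<r_v$ on $\mathcal D_0=\mathcal D(\ell_0,\eta_0)$. We work in $\mathcal D_0$. Implicit constants may depend on the solution, but not on $\ell,\eta$.

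### 6.1. Bounds for the metric

**Lemma 6.1.** *On $\mathcal D_0$ we have $R_v\approx1$, $-R_u\approx1$, $R\approx x$ and $\Omega^2\lesssim x^{-1/2}$.*

*Proof.* Since $f\ge2m_0/r$,
$$\Omega^2=\frac{|R_u|R_v}{Rf}\le\frac{|R_u|R_v}{2m_0r}.$$
By (2.4),
$$|\partial_u\log R_v|\le\frac{|\partial_ur^3|}{2m_0},\qquad \big|\partial_v\log|R_u|\big|\le\frac{|\partial_vr^3|}{2m_0}.$$
The function $r$ is bounded and monotone along null rays. Integrate the first inequality from $u=-\ell_0$, and the second from the axis, where $-R_u=R_v$. ∎

The map $G$ is singular at the axis, so we pass to the Ernst variables. By (2.6) there is a function $Y$ with
$$Y_v=X^2R^{-1}W_v,\qquad Y_u=-X^2R^{-1}W_u.$$
The map $\Phi=(X,Y)$ is smooth and even in $x$. We regard it as taking values in the half-plane with metric $X^{-2}(dX^2+dY^2)$. With the unit vector field $n=X\partial_X$, equations (2.3), (2.4) and (2.6) give
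$$D_u(\sqrt R\,\Phi_v)=-\frac{R_v\Phi_u}{2\sqrt R}-\frac32\sqrt R\,\Omega^2n,\qquad D_v(\sqrt R\,\Phi_u)=-\frac{R_u\Phi_v}{2\sqrt R}-\frac32\sqrt R\,\Omega^2n, \tag{6.1}$$
$$\partial_v\log\frac{X\Omega^2}{R_v}=\frac{R|\Phi_v|^2}{2R_v}. \tag{6.2}$$

### 6.2. The energy estimate

Put
$$\theta=\sqrt x\,\Phi_v,\qquad \zeta=\sqrt x\,\Phi_u,\qquad E(u,v)=\int_u^v|\theta(u,v')|^2dv'.$$

**Lemma 6.2.** *After shrinking $\mathcal D_0$, we have on every $\mathcal D(\ell,\eta)\subset\mathcal D_0$*
$$E(u,v)+\int_{-\ell}^u|\zeta(u',v)|^2du'\lesssim E(-\ell,\eta)+\ell^2. \tag{6.3}$$
*Moreover $|\theta|\lesssim x^{-1/2}$.*

*Proof.* By Lemma 6.1, $\sqrt R\,\Omega^2$ and $R_{uv}$ are bounded. So (6.1) gives
$$\partial_u\frac{R|\Phi_v|^2}{R_v}+\partial_v\frac{R|\Phi_u|^2}{|R_u|}=O(1+|\theta|^2+|\zeta|^2),$$
the terms $\langle\Phi_u,\Phi_v\rangle$ cancelling. Integrate over the past of $(u,v)$ in $\mathcal D(\ell,\eta)$. The axis contributes nothing. The error is bounded by $C\ell^2$ plus $C\ell$ times the supremum of the left side of (6.3) over that past, and is absorbed for small $\ell$.

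For the last claim, integrate the first equation in (6.1). It gives $|\theta|\lesssim1+\int|\zeta|x^{-1}du\lesssim x^{-1/2}$. ∎

Let $\beta=\log R_v$ and $\sigma=\log(R/x)$. Then
$$e^{\sigma(u,v)}=2\int_0^1e^{\beta(u,\,u+s(v-u))}ds. \tag{6.4}$$

**Lemma 6.3.** *The first derivatives of $\beta$ and $\sigma$ are bounded.*

*Proof.* We have $\beta_u=-\frac32\Omega^2R/R_v=O(x^{1/2})$. By (6.2) and the bound $|\Phi_v|\lesssim x^{-1}$,
$$\beta_{uv}=\beta_u\Big(\frac{R_v}R-\frac{X_v}X+\frac{R|\Phi_v|^2}{2R_v}\Big)=O(x^{-1/2}). \tag{6.5}$$
Integrate in $u$, and use (6.4). ∎

Let $\Box\Phi=-D_t\Phi_t+D_x\Phi_x+x^{-1}\Phi_x$ be the flat radial wave map operator. Equation (6.1) takes the form
$$\Box\Phi=2\sigma_u\Phi_v+2\sigma_v\Phi_u+6\Omega^2n. \tag{6.6}$$
Equivalently, with $F=-\frac14\sqrt x\,\Box\Phi$,
$$D_u\theta=-\frac\zeta{4x}+F,\qquad D_v\zeta=\frac\theta{4x}+F,\qquad |F|\lesssim1+|\theta|+|\zeta|. \tag{6.7}$$

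### 6.3. The region near the cone

Let $\mathbf e=x(|\Phi_t|^2+|\Phi_x|^2)=2(|\theta|^2+|\zeta|^2)$ and $K_\ell=\{-5\ell\le u\le v\le0\}\setminus\{O\}$.

**Lemma 6.4.** *If $w$ is bounded on $(0,3]$ and $w(s)\to0$ as $s\to0$, then*
$$\iint_{K_\ell}w(x/\ell)\,\mathbf e\,dt\,dx=o(\ell)\qquad\text{as }\ell\to0.$$

*Proof.* By (6.3), $\iint_{K_\ell}\mathbf e\lesssim\ell$. It therefore suffices to treat the region $x\ge s\ell$ for fixed small $s$. There $|u|\approx\ell$, and the region lies in the wedge $\nu u\le v\le0$ with $\nu=1-2s/5$. In this wedge $x\approx|u|$. Constants may now depend on $s$.

Fix $u_1<u_2<0$. Put $v_*=\nu u_2$ and $\Theta(u)=\sup_{v_*\le v\le0}|\theta(u,v)|$ for $u_1\le u\le u_2$. Integrating the second equation in (6.7) from $v=0$ gives
$$|\zeta(u,v)|\lesssim|\zeta(u,0)|+\frac{|v_*|}{|u|}\Theta(u)+|v_*|,\qquad v_*\le v\le0. \tag{6.8}$$
Inserting this in the first equation,
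$$\Theta(u)\lesssim|u_1|^{-1/2}+\int_{u_1}^u\Big(\frac{|\zeta(u',0)|}{|u'|}+\frac{|v_*|}{u'^2}\Theta(u')\Big)du'.$$
Since $\int_{u_1}^{u_2}|v_*|u'^{-2}du'\le1$, Gronwall's inequality yields
$$\Theta(u_2)\lesssim|u_1|^{-1/2}+|u_2|^{-1/2}\|\zeta(\cdot,0)\|_{L^2(u_1,0)}.$$

By (6.3), $\zeta(\cdot,0)$ is square integrable. Let $u_2\to0$ and then $u_1\to0$. We find that $|\theta|=o(|u|^{-1/2})$ uniformly in the wedge. By (6.8), $|\zeta(u,v)|\lesssim|\zeta(u,0)|+o(|u|^{-1/2})$ there. Squaring and integrating proves the lemma. ∎

### 6.4. The region near the axis

**Proposition 6.5.** $\liminf_{u\to0}E(u,0)=0$.

*Proof.* Choose a smooth cutoff $0\le\chi_1(t,x)\le1$ supported in $\{-4\le t\le-1,\ x\le1\}$. Let it be independent of $x$ near $x=0$ and equal to $1$ on $\{-3\le t\le-2,\ x\le\frac12\}$. Put $\chi=\chi_1(t/\ell,x/\ell)$ and $L=\log(10\ell/x)$. Then $L\ge1$ on $K_\ell$. All integrals below are over $K_\ell$.

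*The kinetic energy.* We use the identity
$$x|\Phi_t|^2=\tfrac12\partial_x(x\mathbf e)-\partial_t\big(x^2\langle\Phi_t,\Phi_x\rangle\big)-x^2\langle\Box\Phi,\Phi_x\rangle.$$
By (6.7), the last term is $O(x(1+\mathbf e))$. Multiply by $\chi L^{1/2}$ and integrate by parts. By Lemma 6.4,
$$\iint\chi L^{1/2}x|\Phi_t|^2\lesssim\iint\Big(L^{-1/2}+\frac x\ell L^{1/2}\Big)\mathbf e+\ell^2=o(\ell). \tag{6.9}$$

*The radial energy.* Let $d$ be the hyperbolic distance to the value of $\Phi$ at $(u,v)=(-5\ell,0)$. Join a point of $\operatorname{supp}\chi$ to $(-5\ell,0)$ by an ingoing segment and a segment of $u=-5\ell$. Cauchy–Schwarz and (6.3) give $d(\Phi)\lesssim L^{1/2}$.

The function $k=d^2/2$ has $|\nabla k|=d$, and the eigenvalues of its Hessian lie in $[1,1+d]$. Hence
$$\Box(k\circ\Phi)\ge|\Phi_x|^2-(1+d)|\Phi_t|^2-d\,|\Box\Phi|.$$
Multiply by $\chi x$ and integrate by parts once. We obtain
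$$\iint\chi x|\Phi_x|^2\lesssim\iint\chi L^{1/2}x|\Phi_t|^2+\iint L^{1/2}\Big(\frac{(x\mathbf e)^{1/2}}\ell+x^{1/2}\Big).$$
By Cauchy–Schwarz, the last integral is at most $C\big(\ell\iint(x/\ell)L\mathbf e\big)^{1/2}+C\ell^{5/2}$. This is $o(\ell)$ by Lemma 6.4.

Together with (6.9), we get $\iint\chi\mathbf e=o(\ell)$. Adding the region $x\ge\ell/2$ by Lemma 6.4, we conclude that $\int_{-3\ell}^{-5\ell/2}E(u,0)\,du=o(\ell)$. ∎

For fixed $\ell$, $E(-\ell,\eta)$ is continuous in $\eta$. So (6.3) gives the following.

**Corollary 6.6.** *For every $\varepsilon>0$ there is a region $\mathcal D(\ell,\eta)$ in which $\int|\zeta|^2du\le\varepsilon^2$ along every ingoing ray.*

## 7. A weighted estimate for the linear system

Let $D=\{u_0\le u\le u_1,\ u\le v\le v_1\}$, where $u_0<u_1\le v_1\le u_0+2$. Thus $x\le1$ on $D$. For functions on $D$ define
$$[\theta]=\sup x^{1/10}|\theta|,\qquad \{\zeta\}=\sup_{v,\;s>0}s^{-2/5}\Big(\int_{x\le s}|\zeta|^2du\Big)^{1/2},\qquad \|F\|_*=\sup_v\Big(\int x^{1/2}|F|^2du\Big)^{1/2}.$$
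Dyadic summation gives, along each ingoing ray and for $\alpha<2/5$,
$$\|x^{-\alpha}\zeta\|_{L^2(x\le s)}\lesssim s^{\frac25-\alpha}\{\zeta\},\qquad \int_{x\le s}\frac{|\zeta|}{\sqrt x}\,du\lesssim s^{\frac25}\{\zeta\},\qquad \int_{x\ge s}\frac{|\zeta|}x\,du\lesssim s^{-\frac1{10}}\{\zeta\}. \tag{7.1}$$

**Proposition 7.1.** *There are universal constants $\varepsilon_0,C>0$ with the following property. Let $\theta,\zeta$ be complex functions with $\theta/\sqrt x,\ \zeta/\sqrt x\in C^1(D)$ that solve*
$$\partial_u\theta=-\frac\zeta{4x}+F,\qquad \partial_v\zeta+iA\zeta=\frac\theta{4x}+F, \tag{7.2}$$
*where $A$ is real and $|A|\le\varepsilon_0/x$. Then*
$$[\theta]+\{\zeta\}\le C\Big(\sup_{u=u_0}x^{1/10}|\theta|+\|F\|_*\Big).$$

*Proof. Step 1: the bound for $\zeta$.* We have
$$\partial_u|\theta|^2+\partial_v|\zeta|^2=2\operatorname{Re}\big(\bar F(\theta+\zeta)\big).$$
Let $(u,v)\in D$ have $x=s$, and integrate over $D\cap\{u'\ge u,\ v'\le v\}$. Using (7.1) with $\alpha=1/4$,
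$$\int_{x\le s}|\zeta(u',v)|^2du'\lesssim s^{4/5}[\theta]^2+s^{23/20}\|F\|_*\big([\theta]+\{\zeta\}\big).$$
Hence $\{\zeta\}\lesssim[\theta]+\|F\|_*$.

*Step 2: rescaling.* Suppose that the bound for $\theta$ fails. Then there is a sequence of solutions with $[\theta_n]=1$ for which $\sup x|A_n|$, $\|F_n\|_*$ and the data term all tend to zero. Choose a point $(u_n,v_n)$, with $x=x_n$, at which $x^{1/10}|\theta_n|\ge\frac12$. Replace $\theta_n$ by $x_n^{1/10}\theta_n(v_n+x_nu,\,v_n+x_nv)$. Rescale $\zeta_n$ in the same way, and $A_n,F_n$ accordingly.

We obtain solutions of (7.2) on $D_n=\{-L_n\le u\le-2,\ u\le v\le0\}$ with
$$[\theta_n]\le1,\qquad \{\zeta_n\}\lesssim1,\qquad |\theta_n(-2,0)|\ge\tfrac12.$$
The quantities $\sup x|A_n|$, $\|F_n\|_*$ and $\sup_{u=-L_n}x^{1/10}|\theta_n|$ tend to zero. So does $\sup_v\int|F_n|\,du$, since before rescaling $\int|F|\,du\lesssim\|F\|_*$. Extend $\zeta_n$ by zero to $Z=\{u<-2,\ u<v<0\}$.

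*Step 3: $\zeta_n\rightharpoonup0$ in $L^2$ on bounded subsets of $Z$.* Let $\xi\in C_c^\infty(Z)$ be real. Solve
$$\partial_u\tilde\theta=-\frac{\tilde\zeta}{4x},\qquad \partial_v\tilde\zeta=\frac{\tilde\theta}{4x}+\xi$$
backwards in time, with zero data to the future of $\operatorname{supp}\xi$. Write $\tilde\theta,\tilde\zeta=\frac12\sqrt x\,(p\pm q)$. The system becomes the radial case of $\partial_tp=\operatorname{div}\vec q$, $\partial_t\vec q=\nabla p$ on $\mathbb R^{2+1}$, with a smooth compactly supported source. Its solution is smooth and is supported in the past of $\operatorname{supp}\xi$. In particular it vanishes on $u=-2$ and on $v=0$.

At early times $(p,q)=(\psi_t,\psi_x)$, where $\psi$ is a free wave with smooth compactly supported data. The classical decay estimate [19, §6.2] gives $|\partial\psi|\lesssim(1+|t|+x)^{-1/2}(1+|v|)^{-3/2}$. Hence $|\tilde\theta|\lesssim(1+|v|)^{-3/2}$.

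Now
$$\partial_u(\theta_n\tilde\theta)+\partial_v(\zeta_n\tilde\zeta)=\zeta_n\xi-iA_n\zeta_n\tilde\zeta+F_n(\tilde\theta+\tilde\zeta).$$
Fix a large $L$ and integrate over $D_n\cap\{u\ge-L\}$. The terms with $A_n$ and $F_n$ tend to zero, by (7.1) and the bound $\tilde\theta,\tilde\zeta=O(\sqrt x)$. The only boundary term lies on $u=-\min(L,L_n)$. If $L_n\le L$, it is bounded by a constant times the data term. Otherwise it is at most
$$C\int_{-L}^0(v+L)^{-1/10}(1+|v|)^{-3/2}dv\lesssim L^{-1/10}.$$
Letting $n\to\infty$ and then $L\to\infty$ gives $\iint\zeta_n\xi\to0$. Since $\{\zeta_n\}\lesssim1$, the claim follows.

*Step 4: the contradiction.* Integrating the first equation in (7.2) along $v=0$ and using (7.1),
$$\theta_n(-2,0)=-\int_{-L}^{-2}\frac{\zeta_n(u,0)}{2|u|}\,du+O(L^{-1/10})+o(1).$$
For $-1\le v\le0$, the second equation gives
$$\int_{-L}^{-2}|\zeta_n(u,0)-\zeta_n(u,v)|\,du\le C_L|v|.$$
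We may thus replace $\zeta_n(u,0)$ by its average over $-\delta\le v\le0$, at the cost of $C_L\delta$. The averaged integral tends to zero by Step 3. Letting $\delta\to0$ and then $L\to\infty$ gives $\theta_n(-2,0)\to0$, a contradiction. ∎

## 8. Small energy implies regularity

We apply Proposition 7.1 on the compact sets $\mathcal D(\ell,\eta)\cap\{u\le u_1\}$, with bounds independent of $u_1<0$. For an $\mathbb R^2$-valued function $w$ put
$$\|w\|=\sup|w|+[\sqrt x\,w_v]+\{\sqrt x\,w_u\}.$$
Let $\Box_0=-\partial_t^2+\partial_x^2+x^{-1}\partial_x$. The case $A=0$ of Proposition 7.1, together with (7.1), gives
$$\|w\|\lesssim\sup_{u=-\ell}(|w|+|w_v|)+\|\sqrt x\,\Box_0w\|_*. \tag{8.1}$$

### 8.1. A subcritical bound for $\Phi$

**Lemma 8.1.** *On some $\mathcal D(\ell,\eta)$, the map $\Phi$ stays in a compact subset of $\mathbb H^2$ and $\|\Phi\|<\infty$.*

*Proof.* Take the region given by Corollary 6.6. Choose an orthonormal frame along $\Phi$ that is parallel along $u=-\ell$ and along every ingoing ray. In this frame $D_u=\partial_u$ and $D_v=\partial_v+iA$, with $A=0$ on $u=-\ell$. Since the target has curvature $-1$,
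$$|\partial_uA|\le|\Phi_u||\Phi_v|\lesssim x^{-3/2}|\zeta|.$$
Cauchy–Schwarz gives $|A|\lesssim\varepsilon/x$, with a constant independent of $\varepsilon$. Moreover $\|F\|_*\lesssim1$, by (6.7) and Lemma 6.2.

For small $\varepsilon$, Proposition 7.1 applies to (6.7) and bounds $[\theta]+\{\zeta\}$. By (7.1), the images of the ingoing rays have bounded length. So $\Phi$ stays in a compact set, on which the hyperbolic and Euclidean norms are equivalent. ∎

### 8.2. Time derivatives

Put $\lambda(u)=e^{\beta(u,u)}$ and
$$J(u,v)=\int_u^v\frac{R|\Phi_v|^2}{2R_v}(u,v')\,dv'.$$
Equations (2.2), (6.2) and (6.5) give
$$X\Omega^2=4\lambda e^{\beta+J},\qquad \beta_u=-\frac{6\lambda Re^J}X,\qquad \beta_{uv}=-\frac{6\lambda e^J}X\Big(R_v-\frac{RX_v}X+\frac{R^2|\Phi_v|^2}{2R_v}\Big). \tag{8.2}$$
In the coordinates $(X,Y)$, with Christoffel symbols $\Gamma^A_{BC}$, equation (6.6) reads
$$\Box_0\Phi^A=4\Gamma^A_{BC}(\Phi)\Phi^B_u\Phi^C_v+2\sigma_u\Phi^A_v+2\sigma_v\Phi^A_u+6X\Omega^2\delta^A_1. \tag{8.3}$$

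**Lemma 8.2.** *For every $k$ there is a region $\mathcal D(\ell,\eta)$ on which $\|\partial_t^j\Phi\|$ and $\sup|\partial_t^j\nabla\beta|$ are finite for all $j\le k$.*

*Proof.* The case $k=0$ is given by Lemmas 6.3 and 8.1. Assume the statement for $k-1$ on some region, and consider a smaller one $\mathcal D(\ell,\eta)$. Let $N=\|\partial_t^k\Phi\|$ on $\mathcal D(\ell,\eta)\cap\{u\le u_1\}$, which is finite. Below, $C$ is independent of $\ell,\eta,u_1$, while $C'$ is independent of $u_1$ only.

Since $\partial_t=\partial_u+\partial_v$, the functions $\partial_t^j\beta$ are bounded for $j\le k$. Hence so are $\partial_t^j\lambda$ and, by (6.4), $x^{-1}\partial_t^jR$. We also have $|\partial_t^j\Phi_v|\le x^{-3/5}\|\partial_t^j\Phi\|$.

In any product to which $\partial_t^k$ is applied, at most one factor receives all $k$ derivatives. The operator $\partial_t$ commutes with the integral defining $J$. So $\partial_t^jJ$ is bounded for $j<k$, and
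$$|\partial_t^kJ|\le C(1+N)\int_0^xs^{-1/5}ds.$$
By (8.2),
$$|\partial_t^k(X\Omega^2)|+|\partial_t^k\beta_u|+|\partial_t^k\beta_{uv}|\le C(1+N).$$
Integrating the last term from $u=-\ell$, and using (6.4),
$$|\partial_t^k\nabla\beta|+|\partial_t^k\nabla\sigma|\le C'+CN. \tag{8.4}$$

Now apply $\partial_t^k$ to (8.3). Each quadratic term pairs a $u$-derivative with a $v$-derivative. By (7.1) with $\alpha=7/20$,
$$\|\sqrt x\,w_u\tilde w_v\|_*\le C\ell^{1/20}\|w\|\,\|\tilde w\|.$$
For the other terms we use $\|\sqrt x\,\nabla w\|_*\le C\ell^{13/20}\|w\|$, $\|\sqrt x\|_*\le C\ell^{5/4}$ and (8.4). Then (8.1) gives
$$N\le C'+C\ell^{1/20}N.$$
For small $\ell$ this bounds $N$ uniformly in $u_1$, and (8.4) completes the induction. ∎

### 8.3. Proof of Theorem 5.1

Let $\mathcal K=\{t<0,\ 0\le x\le t+\ell_0\}$. Its closure with $O$ removed lies in $\mathcal Q$. By Lemma 8.2 and compactness, the functions
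$$\partial_t^j\Phi,\qquad x^{3/5}\partial_t^j\Phi_x,\qquad \partial_t^j\nabla\beta,\qquad \partial_t^j\nabla\sigma,\qquad \partial_t^j(X\Omega^2)$$
are bounded on $\mathcal K$ for every $j$. Here we used $\Phi_x=2\Phi_v-\Phi_t$.

Put $H=\Phi_{xx}+x^{-1}\Phi_x$, so that
$$x^{-1}\Phi_x(t,x)=\int_0^1sH(t,sx)\,ds. \tag{8.5}$$
By (8.3), $\partial_t^jH=O(x^{-6/5})$. So (8.5) gives $\partial_t^j\Phi_x=O(x^{-1/5})$. Repeating this once, we get $\partial_t^jH=O(x^{-2/5})$, and $\partial_t^j\Phi_x$ is bounded.

Let $\mathcal C^k$ be the algebra of functions on $\mathcal K$ for which $\partial_t^j\partial_x^i$ is bounded for all $j$ and all $i\le k$. We have shown that $\Phi,\beta\in\mathcal C^1$. Suppose that $\Phi,\beta\in\mathcal C^k$ with $k\ge1$.

- By (6.4), $\sigma\in\mathcal C^k$.
- Both $J$ and $J_v$ lie in $\mathcal C^{k-1}$, and $J_x=2J_v-J_t$. Hence $J\in\mathcal C^k$.
- By (8.2), $X\Omega^2$ and $\beta_u$ lie in $\mathcal C^k$. Since $\beta_x=\beta_t-2\beta_u$, we get $\beta\in\mathcal C^{k+1}$.
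- By (8.3), $H\in\mathcal C^{k-1}$. Then (8.5) and $\Phi_{xx}=H-x^{-1}\Phi_x$ give $\Phi\in\mathcal C^{k+1}$.

Thus all derivatives of $\log X$, $Y$, $\log(R/x)$ and $\log\Omega$ are bounded on $\mathcal K$. The same holds for $W$, since $W_x=RX^{-2}Y_t$ and $W=0$ on the axis.

For each $t<0$ these functions are smooth and even in $x$ and satisfy (2.2). By Whitney's theorem on even functions [24], all their derivatives with respect to $(t,x^2)$ are bounded near $O$. So the components of $g$ in the coordinates $(t,x\cos\varphi,x\sin\varphi,z)$ extend smoothly and nondegenerately to $t=0$ near $O$.

The rest of the slice $t=0$, and the whole region below it, lie in $\{u<0\}\subset\mathcal Q$. By (C1), $O\in\mathcal Q$. This proves Theorem 5.1, and with it Theorems 1.5 and 1.6. ∎
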